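\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,stmaryrd}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\en}{\mathfrak{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nm}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Exponential decay in the random field $O(N)$ model]
{Exponential decay of correlations in the ground state\\ of the random field $O(N)$ model}
\author{Claude}
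\date{Autonomous unpublished manuscript}

\begin{abstract}
For $N$ above an absolute constant, the random field $O(N)$ model on $\Z^2$ and $\Z^3$ is shown to have a unique ground state at every disorder strength $\eps>0$. Almost surely, the influence of the boundary conditions on a spin decays exponentially. At weak disorder the decay sets in at the Imry--Ma length $\eps^{-2/(4-d)}$, up to a power of $\log(1/\eps)$. The proof uses no correlation inequalities.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The Imry--Ma phenomenon for continuous spins}

Imry and Ma~\cite{IM75} argued that a quenched random field, however weak, destroys the magnetization of a ferromagnet in dimensions $d\le2$, and in dimensions $d\le4$ when the spins have a continuous symmetry. Aizenman and Wehr~\cite{AW90} proved this for the spatial average of the magnetization. Much more is now known for the planar Ising model. Following the bounds of~\cite{C18,AP19}, Ding and Xia~\cite{DX21} and Aizenman, Harel and Peled~\cite{AHP20} showed that the influence of the boundary on a single spin decays exponentially at every disorder strength. The first open question of~\cite{AHP20} asks what happens for continuous spins in dimensions $2\le d\le 4$. We address it here at zero temperature, for $d=2,3$ and large $N$.

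A configuration of the random field $O(N)$ model is a map $\sigma$ from $\Z^d$ to the unit sphere $\Sp\subset\R^N$. The formal Hamiltonian is
\begin{equation}\label{eq:H}
H(\sigma)=\frac12\sum_{\{x,y\}:\,x\sim y}|\sigma_x-\sigma_y|^2-\sum_x h_x\cdot\sigma_x,
\qquad h_x=\frac{\eps}{\sqrt N}\,\omega_x ,
\end{equation}
where the $\omega_x$ are independent standard Gaussian vectors in $\R^N$. We call $\sigma$ a \emph{minimizer in} $\Lambda$ if no change of the spins in $\Lambda$ lowers its energy. A \emph{ground state} is a minimizer in every finite set. Let $\Lambda_x(L)$ be the $\ell^\infty$ ball of radius $L$ about $x$, and let $\Lambda(L)=\Lambda_0(L)$. The boundary influence is the non-increasing function
\begin{equation}
I(L):=\sup\big\{|\sigma_0-\sigma'_0|\ :\ \sigma,\sigma'\text{ are minimizers in }\Lambda(L)\big\}.
\end{equation}
The boundary conditions in this supremum may depend on the field.

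The proofs for the Ising model rest on monotonicity, which is not available for~\eqref{eq:H}. The closest earlier result is that of Dario, Harel and Peled~\cite{DHP24}. They bound the boundary effect on the \emph{spatially averaged} magnetization by a negative power of $L$ for $d=2,3$, and of $\log\log L$ for $d=4$, at all temperatures and for all $N\ge2$. Such bounds do not control a single spin. To our knowledge, even uniqueness of the ground state was not known at weak disorder for any $N\ge2$. Without a field, exponential decay in the plane for $N\ge3$ at positive temperature was recently proved in~\cite{OAI26,DHY26}. That decay is caused by thermal fluctuations, which are absent here.

Comparing the elastic energy $L^{d-2}$ of a box with its field energy $\eps L^{d/2}$ singles out the length of Larkin~\cite{L70} and Imry--Ma,
\[
\xi:=\max\{1,\eps^{-2/(4-d)}\}.
\]

\begin{thm}\label{thm:main}
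Let $d\in\{2,3\}$. There is $N_0$ such that for every $N\ge N_0$ the following holds, with constants $c,C>0$ that depend only on $d$ and $N$. Let $\eps>0$ and $\ell_*:=\xi\log^{20}(2+\eps+\eps^{-1})$. Then, for all $L\ge1$,
\begin{equation}\label{eq:main}
\P\big(I(L)>Ce^{-cL/\ell_*}\big)\le C\exp\big(-c(L/\ell_*)^{1/40}\big).
\end{equation}
If $\eps\le c$, then also $\P(I(c\xi)\ge1)\ge\frac12$.
\end{thm}

By the Borel--Cantelli lemma, almost surely
\[
\limsup_{L\to\infty}L^{-1}\log I(L)\le -c/\ell_* .
\]
The same holds around every site, so there is almost surely exactly one ground state.

The threshold $N_0$ does not depend on $\eps$. For a fixed model, therefore, the exponential decay found at strong disorder persists to arbitrarily weak disorder, in three dimensions as well as in two. The theorem does not settle the whole question of~\cite{AHP20}: it says nothing about positive temperature, small $N$, or $d=4$. Also, the exceptional probability in~\eqref{eq:main} is only stretched exponential, so for the average $\E I(L)$ we obtain only a stretched exponential bound.

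\subsection{Key ingredients}\mbox{}

\smallskip\noindent\emph{Completing the square.}
Since $|\sigma_x|=1$, for every $m>0$ we may write
\begin{equation}\label{eq:square}
H(\sigma)=\tfrac12\big\langle\sigma-X,(-\Delta+m^2)(\sigma-X)\big\rangle+\text{const},\qquad X=(-\Delta+m^2)^{-1}h .
\end{equation}
At weak disorder, a mass $m\asymp1/\xi$ gives $\E|X_x|^2=1$. Then $X$ is nearly a spin configuration when $N$ is large. This is the classical solution of the spherical limit~\cite{LT74}; for rigorous $1/N$ expansions without disorder see~\cite{K80}. By itself it only reaches $N\ge N_0(\eps)$. The reason is that the short wavelengths of the field produce terms of relative size $1/N$ whose coefficients diverge as $\eps\to0$. For anisotropic fields, terms of this kind create long-range order~\cite{Cr12}.

\smallskip\noindent\emph{A change of spin variables.}
We remove the short wavelengths, one scale at a time, by random diffeomorphisms of the sphere, one for each site. The divergent terms never have to be computed, because by $O(N)$ symmetry their mean is constant on the sphere. The iteration is of KAM type, and each step resembles the construction of a corrector in homogenization. Related ideas appear in the theory of singular stochastic equations: see~\cite{BGHZ22} for the role of symmetry and~\cite{IORT20} for renormalized energies.

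\smallskip\noindent\emph{Good blocks.}
In the new variables, the regularity theory of harmonic maps~\cite{SU82,HL87} applies. Together with~\eqref{eq:square}, it shows that most blocks of size comparable to $\xi$ contract the disagreement between any two minimizers.

\smallskip\noindent\emph{Resonances.}
At fixed $N$ the bad blocks have positive density. Near them the energy may have almost degenerate minima, which can amplify a small disagreement. We prove nonlinear analogues of the estimates of Wegner~\cite{W81} and Minami~\cite{M96}, the second by a volume argument in the manner of Aleksandrov. They are used in a multiscale analysis modelled on that of Fr\"ohlich and Spencer~\cite{FS83}. This gives stretched exponential decay.

\smallskip\noindent\emph{A bootstrap.}
As in~\cite{AHP20}, the last step turns a sufficiently fast decay into an exponential one. The mechanism is different, and consists of linearizing around a non-degenerate minimizer.

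\smallskip
Sections~\ref{sec:nf}--\ref{sec:exp} carry out these steps in turn.

\subsection{Conventions}
On $\Z^d$, $|\cdot|$ is the $\ell^\infty$ norm. For fields, $\|\cdot\|_A$ is the $\ell^2$ norm over $A$. We write $\nabla_if(x)=f(x+e_i)-f(x)$, with adjoint $\nabla_i^*$, so that $-\Delta=\sum_i\nabla_i^*\nabla_i$. The \emph{cell} at $x$ is $x+\{0,1\}^d$. We write $|Df|(x)$ and $|f|_*(x)$ for the maxima of $|f_y-f_x|$ and of $|f_y|$ over $y$ in this cell. Unless stated otherwise, constants depend only on $d$, and in particular not on $N$ or $\eps$.

Let $U$ be finite and $\delta=\sigma'-\sigma$. Exchange the values of $\sigma$ and $\sigma'$ on $U$, and call the results $\tilde\sigma$ and $\tilde\sigma'$. Then
\begin{equation}\label{eq:swap}
[H(\tilde\sigma)-H(\sigma)]+[H(\tilde\sigma')-H(\sigma')]=\sum_{x\in U,\ y\notin U,\ x\sim y}\delta_x\cdot\delta_y .
\end{equation}

\section{A change of spin variables}\label{sec:nf}

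In this section $\eps$ is small, and the model is placed on a torus $\T$ whose side lies between $\xi$ and $14M\xi$. Let $\BB(\rho)$ be the Euclidean ball of radius $\rho$ in $\mathbb C^N$. The dot product is extended to $\mathbb C^N$ bilinearly. All holomorphic functions below are real at real arguments.

\begin{prop}\label{prop:nf}
Let $\tau>0$ be small, $0<\theta<\tau$ and $M\ge1$. Suppose that $\eps$ is small, depending on $\tau$ and $\theta$, and that $N$ is large, depending on $M$. Then there are scales $r'\le r$ with
\[
c(\tau)\xi\le r\le\tau\xi,\qquad r'\ge c(\tau,\theta)\xi,
\]
and a kernel $q$ supported in $\Lambda(2r')$ with $\sum q=1$ and $|\nabla^kq|\le C_k(r')^{-d-k}$, for which the following holds.

Let $H^1=H$, and let $H^0$ be the Hamiltonian with field $q*h$. With probability at least $1-CM^de^{-N}$ there are, for $\iota\in\{0,1\}$ and $x\in\T$, holomorphic maps $\Phi^\iota_x:\BB(\frac32)\to\BB(2)$ and holomorphic functions $R^\iota_x$ of the spins in the cell at $x$, each spin ranging over $\BB(\frac32)$, such that:
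\begin{enumerate}[(i)]
\item $\Phi_x^\iota$ maps $\Sp$ bijectively onto itself. On $\Sp$, the map $\Phi^\iota_x-\mathrm{id}$ is bounded by $\tau$ and is $\tau$-Lipschitz.
\item For every configuration $s$, writing $\Phi^\iota(s)_x=\Phi^\iota_x(s_x)$,
\[
H^\iota(\Phi^\iota(s))=\mathrm{const}+\cL^\iota(s),\qquad \cL^\iota(s):=\sum_x\Big(\tfrac12|\nabla s(x)|^2+R^\iota_x(s)\Big).
\]
\item $|R_x^\iota|\le\tau(r^{-1}+|Ds|)^2$ and $|R^1_x-R^0_x|\le\theta(r^{-1}+|Ds|)^2$.
\item $\Phi^1_x$ and $R^1_x$ are given by formulas that involve only the field in $\Lambda_x(\xi)$ and do not depend on the torus.
\end{enumerate}
\end{prop}

\subsection{Scales, kernels and norms}
Put $\nu=2-d/2$. Fix a small $\kappa>0$, and then a small $g_*=g_*(\kappa,\tau)$. Define
\[
g_0=\eps,\qquad g_{j+1}=g_j^{1-\kappa},\qquad r_j=\xi g_j^{1/\nu},\qquad \lambda_j=g_{j+1}/g_j=g_j^{-\kappa}.
\]
Thus $r_0=1$, $g_j=\eps r_j^\nu$ and $r_{j+1}/r_j=\lambda_j^{1/\nu}\le\lambda_j^2$. Let $J$ be the last index with $g_J\le g_*$. Let $j_0<J$ be the last index with $g_{j_0}\le g_{**}$, for a small $g_{**}=g_{**}(g_*,\theta)$. Set
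\[
Z_j=\max\{1,(g_j/g_{j_0})^{0.1}\},\qquad \eta_j=1/\log(1/g_j),\qquad \rho_j=2-\sum_{i<j}\eta_i .
\]
For small $g_*$ we have $\rho_J\ge\frac32$ and $\eta_j^{-1}\le\lambda_j$, and every $\lambda_j$ is large.

\smallskip\noindent\emph{Kernels.}
Let $G$ be the lattice Green function, so that $-\Delta G=\delta_0$. When $d=2$, choose its additive constant so that $G=O(1)$ at distance $r_j$. Let $\Gamma_j$ be $G$ times a smooth cutoff at scale $r_j$, and put $Q_j=\delta_0+\Delta\Gamma_j$. Both kernels are supported in $\Lambda(r_j)$. The standard estimates on $G$ and on differences of harmonic functions~\cite[Chapters 4 and 6]{LL10} give
\begin{equation}\label{eq:kernels}
\begin{gathered}
f=Q_j*f-\Delta\Gamma_j*f,\qquad \textstyle\sum Q_j=1,\qquad|\nabla^kQ_j|\le C_kr_j^{-d-k},\\
\|\Gamma_j\|_{\ell^1}\le Cr_j^2,\qquad |\nabla^k\Gamma_j(x)|\le C(1+|x|)^{2-d-k}\quad(k=1,2,3).
\end{gathered}
\end{equation}
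Sums of $\nabla^2\Gamma_j$ over cubes telescope, and so they are bounded. The usual proof of the Schauder estimate therefore applies to convolution with $\nabla^2\Gamma_{j+1}$. It shows that this operator has norm at most $Cr_{j+1}/r_j$ on Banach-valued functions with the norm
\[
\sup|f|+\sup_{x\ne y}|f(x)-f(y)|\,(r_j/|x-y|)^{0.1}.
\]

Let $q_j=Q_j*\dots*Q_1$ and $h_j=q_j*h$, with $h_0=h$. Comparing $Q_j*q_{j-1}$ with $Q_j$ gives $\|q_j\|_{\ell^1}\le C+C\|q_{j-1}\|_{\ell^1}r_{j-1}/r_j$. These norms are thus bounded, and hence $|\nabla^kq_j|\le C_kr_j^{-d-k}$. We will take $r=r_J$, $r'=r_{j_0}$ and $q=q_{j_0}$.

\smallskip\noindent\emph{Norms.}
We shall construct decreasing events $\cG_j$, each invariant under $\omega\mapsto O\omega$ for $O\in O(N)$. Let $f(x,\omega,\iota)$ take values in a Banach space, where $\omega\in\cG_j$ and $\iota\in\{0,1\}$. For a centre $v\in\T$ put
\[
\mathsf D_{j,v}=N^{-1/2}\|\omega-\omega'\|_{\Lambda_v(10r_j)} .
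\]
For $x,y\in\Lambda_v(r_j)$ consider the three difference quotients
\[
\frac{f(x)-f(y)}{(|x-y|/r_j)^{0.1}},\qquad
\frac{f(\omega)-f(\omega')}{\mathsf D_{j,v}},\qquad
Z_j\big(f(\iota=1)-f(\iota=0)\big),
\]
with the convention $0/0=0$. Applying any subset of these operations gives one of eight quantities. Add their suprema, and let $\nm f_j$ be the maximum of this sum over $v$. By the Leibniz rule, a multilinear map $T$ satisfies
\begin{equation}\label{eq:leibniz}
\nm{T(f_1,\dots,f_n)}_j\le\|T\|\prod_i\nm{f_i}_j .
\end{equation}

\subsection{The induction}
We claim that on $\cG_j$ there are maps $\Phi_j^\iota$ such that, for all configurations $s$,
\begin{equation}\label{eq:form}
H^\iota(\Phi_j^\iota(s))=\mathrm{const}+\sum_x\Big(\tfrac12|\nabla s(x)|^2+U(x;s_x)+\sum_ia_i(x;s_x)\cdot\nabla_is(x)+A(x;s)\Big),
\end{equation}
where $U(x;s)=V(x;s)-h_j(x)\cdot s$ and
\begin{equation}\label{eq:ind}
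\nm{r_j^2h_j}_j\le g_j^{0.9},\qquad \nm{r_j^2V}_j+\nm{r_ja}_j\le g_j^{1.4},\qquad \nm A_j\le g_j^{0.8}.
\end{equation}
Here $V$ and $a$ are holomorphic on $\BB(\rho_j)$ and carry the supremum norm. The term $A$ is a holomorphic function of the spins in the cell, each in $\BB(\rho_j)$, and carries the norm $\sup|A|/|Ds|^2$. All these objects depend only on the field within distance $5r_j$ of $x$. They are also \emph{equivariant}, meaning that $V(x;Os;O\omega)=V(x;s;\omega)$, that $a(x;Os;O\omega)=Oa(x;s;\omega)$, and similarly for $A$.

At $j=0$ take $\Phi=\mathrm{id}$, $V=a=A=0$ and
\[
\cG_0=\{|\omega_x|\le\eps^{-0.05}\sqrt N\text{ for all }x\}.
\]
For $j<j_0$, both values of $\iota$ refer to $H^1$. On reaching $j_0$ we restart the version $\iota=0$ from $H^0$, with $\Phi=\mathrm{id}$ and $V=a=A=0$. As $Z_{j_0}=1$, this at most doubles the norms, and the step below has room for that factor.

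We now pass from $j$ to $j+1$. Write $g,\lambda,\eta,r$ for the quantities of index $j$, and $\Gamma,Q,\bar r$ for $\Gamma_{j+1},Q_{j+1},r_{j+1}$. Fix a centre $v$. The weight $\mathsf D_{j+1,v}$ dominates all the weights $\mathsf D_{j,y}$ that enter the computation near $v$. In Steps 1 and 2, $\nm\cdot$ denotes the norm formed with this weight and with the old $r_j$ and $Z_j$.

We lose a fraction of $\eta$ in the radius a bounded number of times, so Cauchy estimates cost powers of $\lambda$. The exponents $C$ in $\lambda^C$ do not depend on $\kappa$. We choose $\kappa$ so that all these factors are at most $g^{-0.01}$.

\smallskip\noindent\emph{Step 1: summation by parts.}
Let convolutions and differences act on $x$ at fixed $s$, and let $\partial$ be the gradient in $s$. Define
\[
F_i=\nabla_i\Gamma*U,\qquad p=\Gamma*\Big(\partial U+\sum_k\nabla_k^*a_k\Big),\qquad \beta_{ki}=\Gamma*(\nabla_ka_i-\nabla_ia_k).
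\]
By~\eqref{eq:kernels} and the Schauder estimate,
\begin{gather}
U=Q*U+\sum_i\nabla_i^*F_i,\qquad a_i+\partial F_i=Q*a_i+\nabla_ip+\sum_k\nabla_k^*\beta_{ki},\label{eq:hodge}\\
\nm F+\nm p+\nm{r\nabla p}+\nm\beta\le\lambda^Cg^{0.9}.\notag
\end{gather}
Write $\simeq$ for equality, on configurations, up to a sum of terms of the same kind as $A$ with norm at most $\lambda^Cg^{0.9}$. Then
\begin{align*}
\sum_x(\nabla_i^*F_i)(x;s_x)&=\sum_x\big(F_i(x;s_{x+e_i})-F_i(x;s_x)\big)\simeq\sum_x\partial F_i(x;s_x)\cdot\nabla_is(x),\\
\sum_{x,i,k}(\nabla_k^*\beta_{ki})(x;s_x)\cdot\nabla_is(x)&\simeq\sum_{x,i,k}\beta_{ki}(x;s_x)\cdot\nabla_k\nabla_is(x)=0 .
\end{align*}
The last equality holds because $\beta$ is antisymmetric. By~\eqref{eq:hodge},
\begin{equation}\label{eq:step1}
\sum_x(U+a\cdot\nabla s)\simeq\sum_x\big(Q*U+(Q*a)\cdot\nabla s+\nabla p\cdot\nabla s\big).
\end{equation}

\smallskip\noindent\emph{Step 2: the new variables.}
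Put
\[
\chi_x(s)=-p(x;s)+(p(x;s)\cdot s)s,\qquad \Psi_x(s)=\sqrt{1-\chi_x\cdot\chi_x}\;s+\chi_x ,
\]
and let $\Phi_{j+1}=\Phi_j\circ\Psi$. On $\Sp$ the vector $\chi_x(s)$ is orthogonal to $s$, so $\Psi_x$ maps $\Sp$ into itself. The map $\Psi_x-\mathrm{id}$ has size and Lipschitz constant at most $g^{0.8}$. Hence $\Psi_x$ is a bijection of $\Sp$, and it maps $\BB(\rho_{j+1})$ into $\BB(\rho_j)$.

Give cell functions the norm $\sup|R|/(r^{-1}+|Ds|)^2$. Give the family $(\chi_y)$, for $y$ in the cell at $x$, the norm $\max_y(\sup|\chi_y|+r\sup|\chi_y-\chi_x|)$. If the latter is at most $c\eta$, then $|D\Psi(s)|\le C(r^{-1}+|Ds|)$. Therefore the map
\[
(R,\chi)\longmapsto R(\Psi(s))+\tfrac12|\nabla\Psi(s)|^2-\tfrac12|\nabla s|^2
\]
between these Banach spaces is holomorphic and bounded on a ball of radius $c\eta$. It vanishes at the origin, and its derivative there is $R+\sum_i\nabla_is\cdot\nabla_i[\chi(s)]$.

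Apply this map with $R=U+a\cdot\nabla s+A$. By its Taylor series and~\eqref{eq:leibniz}, the nonlinear remainder $S$ satisfies $\nm S\le\lambda^Cg^{1.6}$. Since $s_x\cdot\nabla_is(x)=-\frac12|\nabla_is(x)|^2$ on configurations,
\[
\sum_{x,i}\nabla_is\cdot\nabla_i[\chi(s)]\simeq\sum_{x,i}(\nabla_i\chi)(x;s_x)\cdot\nabla_is(x)\simeq-\sum_x\nabla p\cdot\nabla s .
\]
This cancels the last term of~\eqref{eq:step1}.

Next expand $S$ to first order in the increments $s_y-s_x$, and write each increment as a sum of terms $\nabla_is(w)$ along edges of the cell. In the coefficient of $\nabla_is(w)$ replace $s_x$ by $s_w$, and assign this term to the site $w$. All errors are quadratic in $Ds$. We obtain $\sum S\simeq\sum(V^S+a^S\cdot\nabla s)$, where $\nm{r^2V^S}+\nm{ra^S}\le\lambda^Cg^{1.6}$.

Finally, let
\[
\bar V(x;s)=\int V(x;Os)\,dO,\qquad \bar a(x;s)=\int O^{-1}a(x;Os)\,dO,
\]
where the integrals are with respect to Haar measure, at fixed $\omega$. On $\Sp$ the function $\bar V$ is constant and $\bar a$ is a constant multiple of $s$. So $Q*\bar V$ contributes only a constant, and $\sum(Q*\bar a)\cdot\nabla s\simeq0$. We arrive at~\eqref{eq:form} for $j+1$, with
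\[
V^{\rm new}=Q*(V-\bar V)+V^S,\qquad a^{\rm new}=Q*(a-\bar a)+a^S,\qquad \nm{A^{\rm new}-A}\le\lambda^Cg^{0.9}.
\]
Locality and equivariance are preserved.

Passing from $r_j,Z_j$ to $r_{j+1},Z_{j+1}$ multiplies a norm by at most $C\lambda^{0.3}$. Hence
\[
\nm{A^{\rm new}}_{j+1}\le C\lambda^{0.3}g^{0.8}+\lambda^Cg^{0.9}\ll(\lambda g)^{0.8}.
\]
In the same way, $V^S$ and $a^S$ contribute at most $\lambda^Cg^{1.6}\ll(\lambda g)^{1.4}$ to~\eqref{eq:ind}.

\smallskip\noindent\emph{Step 3: concentration.}
It remains to bound
\[
f\in\big\{\bar r^2Q*(V-\bar V),\ \ \bar rQ*(a-\bar a),\ \ \bar r^2h_{j+1}\big\}.
\]
It is enough to bound the supremum, and the Lipschitz constant relative to $\mathsf D_{j+1,v}$, of $f$, of $\bar r\nabla f$, and of $Z_{j+1}$ times their differences in $\iota$. Let $\tilde f$ be any one of these functions.

By the Cauchy--Schwarz inequality, the average of $\mathsf D_{j,y}$ over $y\in\Lambda_v(3\bar r)$ is at most $C(r/\bar r)^{d/2}\mathsf D_{j+1,v}$. Also $(\bar r/r)^{2-d/2}=\lambda$. So in the first two cases the Lipschitz constant of $\tilde f$ is at most $K:=C\lambda^{1.1}g^{1.4}$. In the third case it is at most $K:=Cg_{j+1}$, since $\|q_{j+1}\|_{\ell^2}\le C\bar r^{-d/2}$.

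By equivariance and the invariance of $\cG_j$, we have $\E[\tilde f\mid\cG_j]=0$ at every $(x,s)$. Extend a real component of $\tilde f$ from $\cG_j$ to a $KN^{-1/2}$-Lipschitz function of $\omega$. Inductively $\P(\cG_j)\ge\frac12$, so the mean of the extension is $O(KN^{-1/2})$. Gaussian concentration now gives
\[
\P\big(\cG_j,\ |\text{component}|>\lambda^{0.1}K\big)\le2e^{-cN\lambda^{0.2}} .
\]

By~\eqref{eq:ind}, $\tilde f$ is $\lambda^CK$-Lipschitz in $s$ and in $x/\bar r$. It therefore suffices to take $(x,s)$, and the direction of the component, in a net with at most $M^dg^{-C}\lambda^{CN}$ elements. Let $\cG_{j+1}\subset\cG_j$ be the invariant event that $\sup|\tilde f|\le C\lambda^{0.1}K$ for all the functions $\tilde f$. For small $g_*$,
\[
\P(\cG_j\setminus\cG_{j+1})\le M^d\exp(-N\lambda_j^{0.1}).
\]
Since $C\lambda^{1.2}g^{1.4}\ll(\lambda g)^{1.4}$ and $C\lambda^{0.1}g_{j+1}\ll g_{j+1}^{0.9}$, the induction is complete.

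\begin{proof}[Proof of Proposition~\ref{prop:nf}]
Take $j=J$ and $R=U+a\cdot\nabla s+A$. The failure probabilities add up to at most $CM^de^{-N}$. By~\eqref{eq:ind}, item (iii) holds with $Cg_*^{0.8}$ and $C/Z_J$ in place of $\tau$ and $\theta$. As $g_J\ge g_*^2$, these are small enough for suitable $g_*$ and $g_{**}$. Item (i) holds because $\sum_{j<J}g_j^{0.8}\le Cg_*^{0.8}$. Items (ii) and (iv) are part of the induction.
\end{proof}

\section{Regularity of minimizers}\label{sec:reg}

Let $r\ge1$. Call $\cL=\sum_x\cL_x$ \emph{admissible} if $\cL_x=\frac12|\nabla s(x)|^2+R_x(s)$, where $R_x$ is holomorphic as in Proposition~\ref{prop:nf} and $|R_x|\le2\tau(r^{-1}+|Ds|)^2$. Regard $R_x$ as a function of $s_x$ and of the increments $z=(s_y-s_x)_y$. For spins in the real unit ball, Cauchy's estimates give
\begin{equation}\label{eq:cauchy}
|\partial_s^k\partial_z^lR_x|\le C\tau\,(r^{-1}+|Ds|)^{(2-l)_+},\qquad k+l\le3 .
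\end{equation}
In this section $\tau$ is small and $N\ge3$. The constants depend on neither of them, nor on $r$.

\subsection{Splicing two configurations}
The first lemma is a lattice form of the projection argument of Hardt and Lin~\cite{HL87}.

\begin{lemma}\label{lem:interp}
Let $s,s'$ be configurations, let $\delta=s'-s$, and let $\varphi$ take values in $[0,1]$. Put $W=r^{-2}+|Ds|^2+|D\varphi|^2$. There is a random configuration $s^\varphi=s+\delta^\varphi$, equal to $s$ where $\varphi=0$ and to $s'$ where $\varphi=1$, such that on every cell
\[
\E\big(|D\delta^\varphi|^2+W|\delta^\varphi|_*^2\big)\le C\big(|D\delta|^2+W|\delta|_*^2\big).
\]
\end{lemma}

\begin{proof}
Choose $o$ uniformly in the ball of radius $\frac12$ of a fixed three-dimensional subspace. Let $P(v)$ be the point where the ray from $o$ through $v$ meets $\Sp$, and set $s^\varphi=P(s+\varphi\delta)$.

The derivative of $P$ is bounded and Lipschitz on $\{\frac34\le|v|\le1\}$. This gives the bound on cells where $|\delta|_*\le\frac18$. On the other cells, use $|Ds|\le8|Ds||\delta|_*$ together with
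\[
|P(v)-P(v')|\le C|v-v'|/|v-o|,\qquad \E|v-o|^{-2}\le C.\qedhere
\]
\end{proof}

For configurations $s$ and $s+\delta$, the vector $\delta+\frac12|\delta|^2s$ is tangent to $\Sp$ at $s$. Define
\[
\mathsf q_x(\delta)=\cL_x(s+\delta)-\cL_x(s)-d\cL_x(s)\big[\delta+\tfrac12|\delta|^2s\big].
\]
Taylor's formula and~\eqref{eq:cauchy} give, with $W_0=r^{-2}+|Ds|^2$,
\begin{equation}\label{eq:q}
\tfrac12|\nabla\delta|^2-C\tau|D\delta|^2-CW_0|\delta|_*^2\ \le\ \mathsf q_x(\delta)\ \le\ C\big(|D\delta|^2+W_0|\delta|_*^2\big).
\end{equation}

\begin{lemma}\label{lem:splice}
In the setting of Lemma~\ref{lem:interp}, let $\mathcal T$ be the set of cells on which $\varphi$ is neither identically $0$ nor identically $1$. Suppose that $s$ is a critical point of $\cL$ with respect to the spins in these cells. Then $s^\varphi$ and $s^{1-\varphi}$ can be chosen so that
\[
\big|\cL(s^\varphi)+\cL(s^{1-\varphi})-\cL(s)-\cL(s')\big|+\sum_{\mathcal T}|D\delta^{1-\varphi}|^2\le C\sum_{\mathcal T}\big(|D\delta|^2+W|\delta|_*^2\big).
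\]
\end{lemma}

\begin{proof}
Only cells of $\mathcal T$ contribute to the four-term sum. Expand them around $s$. The first-order terms add up to $d\cL(s)[w]$, for a tangent field $w$ supported on $\{0<\varphi<1\}$, and so they vanish. What remains is
\[
\sum_{\mathcal T}\big(\mathsf q_x(\delta^\varphi)+\mathsf q_x(\delta^{1-\varphi})-\mathsf q_x(\delta)\big).
\]
Now use~\eqref{eq:q} and Lemma~\ref{lem:interp}.
\end{proof}

\subsection{Decay of the energy at small scales}
Given $s$ and a centre $x$, let
\[
E(\rho)=\rho^{2-d}\sum_{\Lambda_x(\rho)}|Ds|^2 .
\]
Let $\mathrm{osc}(\rho)$ be the mean square deviation of $s$ from its average over $\Lambda_x(\rho)$.

\begin{lemma}\label{lem:reg}
There is $\theta_0>0$ with the following property. Let $s$ be a minimizer of an admissible $\cL$ in $\Lambda_x(r)$. Then $E(r/2)\le C$. If in addition $\mathrm{osc}(r)\le\theta_0$, then
\begin{equation}\label{eq:morrey}
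E(\rho)\le C(\rho/r)^{1/2},\qquad1\le\rho\le r/2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $2\le\rho\le r$, and let $e\in\Sp$ be nearest to the average of $s$ over $\Lambda_x(\rho)$. Put $f(a)=\sum_{\Lambda_x(a)}|Ds|^2$. Compare $s$ with the configuration that equals $e$ on $\Lambda_x(a+2)$ and is joined to $s$, by Lemma~\ref{lem:interp}, across a shell of width $w$. This gives
\[
f(a)\le C\big(f(a+w+4)-f(a)\big)+C\rho^d\big(w^{-2}\mathrm{osc}(\rho)+r^{-2}\big).
\]
After adding $Cf(a)$ to both sides, the coefficient of $f(a+w+4)$ becomes a constant below $1$. Iterate from $a=\rho/2$, with widths that start at $c\rho$ and decrease geometrically at a ratio close to $1$. When the width is of order $1$, stop and use the trivial bound $f\le C\rho^d\mathrm{osc}(\rho)$. The result is
\begin{equation}\label{eq:cacc}
E(\rho/2)\le C\,\mathrm{osc}(\rho)+C(\rho/r)^2 ,
\end{equation}
which proves the first claim.

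Criticality means that $d\cL(s)[\phi-(\phi\cdot s)s]=0$ for every vector field $\phi$ supported in $\Lambda_x(r)$. By~\eqref{eq:cauchy} and the identity $s_y\cdot(-\Delta s)_y=\frac12\sum_{w\sim y}|s_w-s_y|^2$, this yields
\[
\Big|\sum\nabla s\cdot\nabla\phi\Big|\le C\sum W_0|\phi|_*+C\tau\sum W_0^{1/2}|D\phi| .
\]
Let $v$ be harmonic in $\Lambda_x(\rho-2)$ and equal to $s$ outside it. Take $\phi$ to solve $-\Delta\phi=s-v$ in this box, with zero boundary values. Because $d\le3$, the Dirichlet Green function has $\ell^2$ norm at most $C\rho^{2-d/2}$. Hence
\[
\sup|\phi|\le C\rho^{2-d/2}\|s-v\|,\qquad \|\nabla\phi\|\le C\rho\|s-v\| .
\]
Writing $\bar E=E(\rho)+(\rho/r)^2$, we obtain $\rho^{-d/2}\|s-v\|\le C(\bar E+\tau\bar E^{1/2})$. The interior gradient estimate for $v$ and~\eqref{eq:cacc} then give, for small $\alpha$ with $\alpha\rho\ge1$,
\[
\bar E(\alpha\rho)\le C\big(\alpha^2+\alpha^{-d}(\bar E(\rho)+\tau^2)\big)\bar E(\rho).
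\]
Fix $\alpha$ small. If $\tau$ and $\bar E(\rho)$ are small enough, the right side is at most $\alpha^{1/2}\bar E(\rho)$. By~\eqref{eq:cacc}, $\bar E(cr)$ is that small when $c$ and then $\theta_0$ are small. Iteration proves~\eqref{eq:morrey}.
\end{proof}

We record two consequences. Let $\psi_\rho(x)$ denote the average of $\psi$ over $\Lambda_x(\rho)$. By the Poincar\'e inequality,
\[
|\psi_\rho(x)-\psi_{2\rho}(x)|^2\le C\rho^{2-d}\|\nabla\psi\|^2_{\Lambda_x(2\rho)} .
\]
Telescoping over dyadic $\rho$ shows, first, that~\eqref{eq:morrey} implies
\begin{equation}\label{eq:holder}
|s_x-s_\rho(x)|\le C(\rho/r)^{1/4}.
\end{equation}
Second, let $W\ge0$ and $\mathsf m(\rho)=\max_x\rho^{2-d}\sum_{\Lambda_x(\rho)}W$. The same telescoping gives, for any $\rho_0\ge1$,
\begin{equation}\label{eq:formbound}
\big\|W^{1/2}|\psi|_*\big\|\le C\sum_{\rho\le\rho_0\text{ dyadic}}\mathsf m(\rho)^{1/2}\,\|\nabla\psi\|+C\,\mathsf m(\rho_0)^{1/2}\rho_0^{-1}\|\psi\| .
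\end{equation}

\section{Good blocks}\label{sec:good}

For an integer $b$, let $B_z=bz+\{0,\dots,b-1\}^d$, and let $B_z^{(n)}$ be the union of the blocks $B_w$ with $|w-z|\le n$. We identify blocks with their labels and measure distances between blocks in terms of labels. For two configurations, define the \emph{disagreement} at $z$ and the unit of energy by
\[
\dd(z)=b^{-d/2}\|\sigma'-\sigma\|_{B_z},\qquad \en=\eps b^{d/2}.
\]
For a set $U$ of blocks, $\partial U$ is the set of blocks at distance $1$ from $U$.

\begin{prop}\label{prop:good}
For all large $N$ and all $\eps>0$ there are:
\begin{itemize}
\item a block size $b$ with $\xi\le b\le C\xi$;
\item events $\{z\text{ is good}\}$, determined by the field in $B_z^{(6)}$, of probability at least $1-e^{-cN}$;
\item deterministic families $\cF_z$ of unit vectors in $\ell^2(B_z^{(1)};\R^N)$, with weights $\mathsf w(f)\ge1$ such that $\sum_{f\in\cF_z}\mathsf w(f)^{-1}\le CN$.
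\end{itemize}
They have the following properties. In (a) and (b), $z$ is good and $\sigma,\sigma'$ are minimizers in $B_z^{(5)}$.
\begin{enumerate}[(a)]
\item $\dd(z)\le e^{-1}\max_{|w-z|\le2}\dd(w)$.
\item Some $f\in\cF_z$ satisfies $|\langle\sigma'-\sigma,f\rangle|\ge cN^{-1/2}\mathsf w(f)\,b^{d/2}\dd(z)$.
\item Let $U$ be a finite set of blocks such that all blocks of $\partial U$ are good. Let $\sigma,\sigma'$ be minimizers in the $6$-neighbourhood of $U$. Then there is a configuration $\sigma''$, equal to $\sigma'$ on $U$ and to $\sigma$ outside $U\cup\partial U$, with
\[
H(\sigma'')-H(\sigma)\le C\,\en\sum_{w:\,\dist(w,\partial U)\le2}\dd(w)^2 .
\]
\end{enumerate}
\end{prop}

We first treat $\eps\le\eps_0$. Take $b=\lceil M\xi\rceil$, and let $\T$ be $B_z^{(6)}$ with periodic boundary conditions. The constants are chosen in the order $\tau,M,\theta,\eps_0,N_0$. We write $o(1)$ for a quantity that becomes arbitrarily small when $M$ is taken large and then $\theta$ small.

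\subsection{A reference configuration}
This is where we use the fact that, for large $N$, the field $X$ in~\eqref{eq:square} has nearly unit length.

\begin{lemma}\label{lem:ref}
There is $m$ with $c\le m\xi\le C$ for which the following holds with probability at least $1-e^{-c'N}$, where $c'=c'(\tau,M,\theta)>0$. There is a configuration $\sigma^\circ$ on $\T$ such that $e:=(-\Delta+m^2)\sigma^\circ-q*h$ satisfies
\[
|e_x|\le\theta\xi^{-2},\qquad |\sigma^\circ_x-\sigma^\circ_y|^2\le C(|x-y|/\xi)^{1/2}+\theta\qquad\text{for all }x,y .
\]
\end{lemma}

\begin{proof}
Let $X=(-\Delta+m^2)^{-1}q*h$. We have $|\hat q(k)|\le C$ and $|\hat q(k)-1|\le Cr'|k|$. Fourier summation thus gives $\E|X_x|^2\asymp(m\xi)^{d-4}$ in the range $1/M\le m\xi\le c/\tau$. So we can choose $m\asymp1/\xi$ with $\E|X_x|^2=1$. Since $d+\frac12<4$, the same summation gives $\E|X_x-X_y|^2\le C(|x-y|/\xi)^{1/2}$.

The kernel $q$ is smooth at the scale $r'\ge c(\tau,\theta)\xi$. By the Sobolev inequality and Gaussian concentration, there is $K=K(\tau,M,\theta)$ such that $|\nabla^kX|\le K\xi^{-k}$ for $k\le3$, with probability at least $1-e^{-N}$.

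Each $X_x\cdot X_y$ is an average of $N$ independent, uniformly sub-exponential variables. Given $\theta'>0$, apply Bernstein's inequality on a net of bounded cardinality. Except on an event whose probability is exponentially small in $N$, all the $X_x\cdot X_y$ are then within $\theta'$ of their means.

The function $f=|X|^2-1$ thus satisfies $|f|\le\theta'$ and $|\nabla^3f|\le CK^2\xi^{-3}$. Interpolate using differences of step $(\theta')^{1/3}\xi$, which exceeds $1$ for small $\eps_0$. This gives $\xi|\nabla f|+\xi^2|\nabla^2f|\le CK^2(\theta')^{1/3}$.

Take $\sigma^\circ=X/|X|$. Then $e=(-\Delta+m^2)\big[((1+f)^{-1/2}-1)X\big]$, and both claims follow for small $\theta'$.
\end{proof}

Call $z$ \emph{good} if the conclusions of Proposition~\ref{prop:nf} and Lemma~\ref{lem:ref} hold on $\T$, and assume this from now on. Define
\[
\cL=\cL^1,\qquad \cL^\circ(s)=\cL^0(s)-\sum_xe_x\cdot\Phi^0_x(s_x),\qquad s^\circ=(\Phi^0)^{-1}(\sigma^\circ).
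\]
Both functionals are admissible, and their cell terms differ by at most $3\theta(r^{-1}+|Ds|)^2$. So the difference of the cell terms obeys~\eqref{eq:cauchy} with $\theta$ in place of $\tau$.

Up to a constant, $\cL^\circ(s)$ is the energy of $\Phi^0(s)$ in the field $(-\Delta+m^2)\sigma^\circ$. By~\eqref{eq:square},
\begin{equation}\label{eq:L2}
\cL^\circ(s)-\cL^\circ(s^\circ)\ge\tfrac12m^2\|\Phi^0(s)-\sigma^\circ\|^2\ge c\xi^{-2}\|s-s^\circ\|^2 .
\end{equation}
In particular $s^\circ$ minimizes $\cL^\circ$. On boxes of radius $r$, its mean square oscillation is at most $C\tau^{1/2}$. We fix $\tau$ so that this is below $\theta_0/4$. Then $s^\circ$ satisfies~\eqref{eq:morrey} everywhere. From now on constants may depend on $\tau$. Until $M$ and $\theta$ are fixed, they do not depend on these two.

Put
\[
W^\circ=r^{-2}+|Ds^\circ|^2,\qquad \|\psi\|_\circ^2=\sum\big(|D\psi|^2+W^\circ|\psi|_*^2\big).
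\]
Since $s^\circ$ is critical, the left side of~\eqref{eq:L2} is the sum of the terms $\mathsf q_x(s-s^\circ)$. Use the lower bound in~\eqref{eq:q}, and then~\eqref{eq:formbound} with $\rho_0$ a small multiple of $r$. Adding a large multiple of~\eqref{eq:L2}, we obtain
\begin{equation}\label{eq:coercive}
\cL^\circ(s)-\cL^\circ(s^\circ)\ge c\|s-s^\circ\|_\circ^2\qquad\text{for all configurations }s .
\end{equation}

\subsection{Minimizers stay close to the reference}
If $\sigma$ is a minimizer of $H$ in $B_z^{(5)}$, then $s=(\Phi^1)^{-1}(\sigma)$ is a minimizer of $\cL$ there.

\begin{lemma}\label{lem:close}
Such an $s$ satisfies~\eqref{eq:morrey} at all centres in $B_z^{(4)}$. Moreover, $\zeta=s-s^\circ$ satisfies
\[
\max_{B_z^{(3)}}|\zeta|=o(1),\qquad \sum_{B_z^{(3)}}|D\zeta|^2|\psi|_*^2\le o(1)\|\psi\|_\circ^2\quad\text{for all }\psi .
\]
\end{lemma}

\begin{proof}
Let $n(a)$ be the part of $\|\zeta\|_\circ^2$ coming from the box of radius $a$ about the centre of $B_z$. By the first claim of Lemma~\ref{lem:reg}, $n(5.3b)\le CM^d\xi^{d-2}$.

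For $a\le5b$, take a cutoff $\varphi$ that drops from $1$ to $0$ between the radii $a+2$ and $a+r$. Apply Lemma~\ref{lem:splice} to $\cL^\circ$ and the pair $(s^\circ,s)$. It gives configurations $s_{\rm in}$, equal to $s$ inside and to $s^\circ$ outside, and $s_{\rm out}$, for which the roles are reversed. By~\eqref{eq:coercive},
\[
c\,n(a)\le\cL^\circ(s_{\rm in})-\cL^\circ(s^\circ)\le\cL^\circ(s)-\cL^\circ(s_{\rm out})+C\big(n(a+2r)-n(a)\big).
\]
Replacing $\cL^\circ$ by $\cL$ on the right costs at most $C\theta M^d\xi^{d-2}$, and $\cL(s)\le\cL(s_{\rm out})$. Hence
\[
n(a)\le\frac{C}{C+1}\,n(a+2r)+C\theta M^d\xi^{d-2}.
\]
Iterating $cM$ times gives $n(4.7b)\le C(e^{-cM}+\theta)M^d\xi^{d-2}=o(1)\,r^{d-2}$.

So $s$ is $o(1)$-close to $s^\circ$ in mean square on each relevant box of radius $r$, and Lemma~\ref{lem:reg} applies to $s$. The uniform bound on $\zeta$ follows from~\eqref{eq:holder}. The last bound follows from~\eqref{eq:formbound}, because $|D\zeta|^2$, restricted to $B_z^{(3)}$, has
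\[
\mathsf m(\rho)\le\min\{C(\rho/r)^{1/2},\ o(1)(r/\rho)^{d-2}\}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:agmon}
Let $s,s'$ be minimizers of $\cL$ in $B_z^{(5)}$, and let $\delta=s'-s$. Every real function $\varphi$ supported in $B_z^{(2)}$ satisfies
\begin{equation}\label{eq:agmon}
\|\varphi\delta\|_\circ^2\le C\sum|D\varphi|^2|\delta|_*^2 .
\end{equation}
\end{lemma}

\begin{proof}
Define the quadratic form
\[
\mathcal B(\psi)=d^2\cL^\circ(s^\circ)[\psi,\psi]-d\cL^\circ(s^\circ)\big[|\psi|^2s^\circ\big].
\]
By~\eqref{eq:cauchy}, $|\mathcal B(\psi)|\le C\|\psi\|_\circ^2$. If $\psi$ is tangent at $s^\circ$, then $\mathcal B(\psi)$ is the second derivative of $\cL^\circ$ along the curve $(s^\circ+t\psi)/|s^\circ+t\psi|$. For such $\psi$, \eqref{eq:coercive} gives $\mathcal B(\psi)\ge c\|\psi\|_\circ^2$.

Now let $\psi=\varphi\delta$. It is orthogonal to $s+s'$, so $\psi\cdot s^\circ=-\frac12\psi\cdot(\zeta+\zeta')$, where $\zeta'=s'-s^\circ$. By Lemma~\ref{lem:close}, the normal part of $\psi$ has norm $o(1)\|\psi\|_\circ$. Therefore $\mathcal B(\psi)\ge c\|\psi\|_\circ^2$ for this $\psi$ too.

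Test the criticality of $s$ and $s'$ against $\varphi^2\delta$, using $\delta\cdot s'=-\delta\cdot s=\frac12|\delta|^2$. With $s_t=s+t\delta$, we get
\[
\int_0^1d^2\cL(s_t)[\delta,\varphi^2\delta]\,dt-\tfrac12d\cL(s)\big[|\psi|^2s\big]-\tfrac12d\cL(s')\big[|\psi|^2s'\big]=0 .
\]
On each cell,
\[
d^2\cL_x[\delta,\varphi^2\delta]-d^2\cL_x[\psi,\psi]=\tfrac12\sum_{y,y'}(\varphi_y-\varphi_{y'})^2\,\partial_y\partial_{y'}\cL_x[\delta_y,\delta_{y'}]=O\big(|D\varphi|^2|\delta|_*^2\big).
\]
After this substitution, replace $\cL$ by $\cL^\circ$, and replace $s_t,s,s'$ by $s^\circ$. The expression becomes $\mathcal B(\psi)$. Put $\mathsf z=|D\zeta|+|D\zeta'|$. By~\eqref{eq:cauchy}, the error on each cell is at most
\[
C(\theta+|\zeta|_*+|\zeta'|_*)\big(|D\psi|^2+W^\circ|\psi|_*^2\big)+C\,\mathsf z|\psi|_*\big(|D\psi|+(W^\circ)^{1/2}|\psi|_*+\mathsf z|\psi|_*\big).
\]
By Lemma~\ref{lem:close} these errors add up to $o(1)\|\psi\|_\circ^2$, and~\eqref{eq:agmon} follows.
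\end{proof}

\subsection{Proof of Proposition~\ref{prop:good} at weak disorder}
Let $s,s'$ correspond to $\sigma,\sigma'$ under $\Phi^1$, and let $\delta=s'-s$. By Proposition~\ref{prop:nf}(i), $|\sigma'-\sigma-\delta|\le\tau|\delta|$ at every site.

\smallskip\noindent\emph{Property (a).}
In~\eqref{eq:agmon} take $\varphi=(e^{-\mu\dist(x,B_z)/r}-e^{-\mu b/r})_+$, with the distance measured between sites. Then
\[
\|\varphi\delta\|^2\le C\mu^2\big(\|\varphi\delta\|^2+e^{-2\mu b/r}\|\delta\|^2_{B_z^{(2)}}\big).
\]
Choose $\mu$ small. Since $b/r\ge M$, property (a) holds for large $M$. We now fix $M$ and $\theta$. Note that $\en\asymp\xi^{d-2}\asymp b^dr^{-2}$.

\smallskip\noindent\emph{Property (b).}
Let $c_1$ be a small constant, and let $k_1$ be the first $k$ with $c_12^{-k}b<2$. For $0\le k\le k_1$, let $\Omega_k$ be the set of sites within distance $(1-2^{-k})b$ of $B_z$. For $k<k_1$, partition $\Omega_k$ into boxes with sides comparable to $c_12^{-k}b$. Partition $\Omega_{k_1}$ into single sites. The $k$-th partition has at most $C2^{kd}$ boxes.

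Let $\cF_z$ consist of the normalized indicators of all these boxes, multiplied by the $N$ coordinate vectors. Give those of the $k$-th partition the weight $\mathsf w=4^{dk}$. Then $\sum\mathsf w^{-1}\le CN$.

Choose $k$ to maximize $8^{-dk}\|\delta\|_{\Omega_k}$, and let $\Pi$ denote averaging over the boxes of the $k$-th partition. If $k<k_1$, then~\eqref{eq:agmon} gives
\[
\|\nabla\delta\|_{\Omega_k}\le C2^kb^{-1}\|\delta\|_{\Omega_{k+1}}\le C2^kb^{-1}\|\delta\|_{\Omega_k}.
\]
For small $c_1$, the Poincar\'e inequality then gives $\|\delta-\Pi\delta\|_{\Omega_k}\le\frac14\|\delta\|_{\Omega_k}$. If $k=k_1$ this bound is trivial. In both cases
\[
\|\Pi(\sigma'-\sigma)\|_{\Omega_k}\ge\tfrac12\|\delta\|_{\Omega_k}\ge c\,8^{dk}b^{d/2}\dd(z).
\]
The square of the left side is a sum of at most $CN2^{kd}$ terms $\langle\sigma'-\sigma,f\rangle^2$, and (b) follows.

\smallskip\noindent\emph{Property (c).}
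By Proposition~\ref{prop:nf}(iv), the maps $\Phi^1_x$ and the functions $R^1_x$ given by different good blocks agree away from the seams of their tori. They define new variables and a functional $\cL$ on $\bigcup_{w\in\partial U}B_w^{(2)}$. Let $\mathcal C=\bigcup_{w\in\partial U}B_w^{(1)}$. Changing one site at a time shows that $H$ and $\cL$ have the same increments between any two configurations that differ only in $\mathcal C$.

Let $\varphi$ equal $1$ on $U$ and vanish at sites farther than $r$ from $U$, with $|D\varphi|\le C/r$. Define $\sigma''$ by $s^\varphi$ where $0<\varphi<1$, by $\sigma'$ where $\varphi=1$, and by $\sigma$ where $\varphi=0$. Define $\sigma'''$ in the same way from $1-\varphi$. Consider
\[
[H(\sigma'')-H(\sigma)]+[H(\sigma''')-H(\sigma')].
\]
This sum involves only the spins in the cells of $\mathcal T$. To evaluate it we may therefore replace $\sigma'$ by $\sigma$ outside $\mathcal C$. It then equals the four-term sum in Lemma~\ref{lem:splice}.

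The second bracket is non-negative because $\sigma'$ is a minimizer. Apply Lemma~\ref{lem:splice}, and then use~\eqref{eq:morrey}, \eqref{eq:formbound} and~\eqref{eq:agmon} in each block $w\in\partial U$. The first bracket is at most $Cr^{-2}\sum_{w\in\partial U}\|\delta\|^2_{B_w^{(2)}}$, which proves (c). \qed

\subsection{Proof of Proposition~\ref{prop:good} for $\eps>\eps_0$}
No change of variables is needed here. Let $b$ be a large constant. On $\T$, choose $m$ so that $X=(-\Delta+m^2)^{-1}h$ has $\E|X_x|^2=1$. Fourier summation shows that $c\eps\le m^2\le\eps$, where $c$ depends only on $\eps_0$.

For a small constant $\theta_1$, call $z$ good if $\big||X_x|-1\big|\le\theta_1$ for all $x\in\T$. This has probability at least $1-e^{-cN}$. The configuration $\sigma^\circ=X/|X|$ then satisfies $|(-\Delta+m^2)\sigma^\circ-h|\le C\theta_1m^2$.

Let $\sigma$ be a minimizer in $B_z^{(5)}$, and let $\zeta=\sigma-\sigma^\circ$. Compare $\sigma$ with the configuration obtained by inserting $\sigma^\circ$ in a box $\Omega\subset B_z^{(5)}$. By~\eqref{eq:swap} and~\eqref{eq:square},
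\[
\tfrac12m^2\|\zeta\|_\Omega^2\le\sum_{x\in\Omega,\ y\notin\Omega,\ x\sim y}|\zeta_x||\zeta_y|+C\theta_1m^2b^d .
\]
Iterating over nested boxes gives $\|\zeta\|^2_{B_z^{(3)}}\le C(e^{-cb}+\theta_1)b^d$. This is small if $b$ is large and then $\theta_1$ is small.

Criticality reads $(-\Delta+\mu)\sigma=h$, where $\mu=\sigma\cdot(h+\Delta\sigma)$. By the last two estimates, $\mu\ge m^2/2$ on $B_z^{(2)}$. Subtract the equations of two minimizers and take the scalar product with $\delta=\sigma'-\sigma$, which is orthogonal to $\sigma+\sigma'$. This gives
\[
(2d+\tfrac12m^2)|\delta_x|\le\sum_{y\sim x}|\delta_y|,
\]
and (a) follows for large $b$. Property (b) holds with single-site vectors of weight $1$. Property (c) follows from~\eqref{eq:swap}, because $\en\ge c$. \qed

\section{Resonances and stretched exponential decay}\label{sec:msa}

Fix a finite set $\Lambda$ and a deterministic boundary condition outside it, and let $\sigma$ be the corresponding minimizer. The minimal energy is concave in $\omega$, hence differentiable almost everywhere, so $\sigma$ is almost surely unique. For a unit vector $f\in\ell^2(\Lambda;\R^N)$, the standard Gaussian $t=\langle\omega,f\rangle$ enters $H$ through the term $-t\,y_f$, where
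\[
y_f(\sigma):=\eps N^{-1/2}\langle\sigma,f\rangle .
\]

\subsection{Two estimates on low-energy excitations}

\begin{lemma}\label{lem:wegner}
For $\gamma>0$, the following holds except with probability $CN^3|\Lambda|^2\gamma/\eps$. Every $\sigma''$ that equals $\sigma$ outside $\Lambda$ satisfies $H(\sigma'')-H(\sigma)\ge\gamma\|\sigma''-\sigma\|^2$.
\end{lemma}

\begin{proof}
Suppose this fails for some $\sigma''$. Then for one of the $N|\Lambda|$ coordinate vectors $f$, the change $a$ in $y_f$ satisfies
\[
H(\sigma'')-H(\sigma)<\gamma'a^2,\qquad \gamma':=\gamma N^2|\Lambda|/\eps^2 .
\]
Say $a>0$. As a function of $t$ alone, $F=-\min H$ is convex, with derivative $y=y_f(\sigma)$ bounded by $\eps N^{-1/2}$. For $v=2\gamma'a$, the trial configuration $\sigma''$ gives $F(t+v)-F(t)-vy(t)\ge\gamma'a^2$. Hence $y(t+v)-y(t)\ge v/(4\gamma')$.

By the Hardy--Littlewood maximal inequality for the measure $dy$, the set of such $t$ has length at most $C\eps N^{-1/2}\gamma'$. Now sum over $f$.
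\end{proof}

The next lemma controls many excitations at once. Its constant is free of the volume, and this is what keeps our estimates uniform in $\eps$. In return, the excitations must share one energy bound.

\begin{lemma}\label{lem:minami}
Let $\Lambda_1,\dots,\Lambda_n\subset\Lambda$ be at mutual distance at least $2$. Let $f_i$ be a unit vector supported in $\Lambda_i$, and suppose that $|y_{f_i}|\le Y$ on all configurations. Given $E,a_1,\dots,a_n>0$, consider the event that for every $i$ there is $\sigma^i$, equal to $\sigma$ outside $\Lambda_i$, with
\[
H(\sigma^i)-H(\sigma)\le E,\qquad|y_{f_i}(\sigma^i)-y_{f_i}(\sigma)|\ge a_i .
\]
This event has probability at most $\prod_i(CYE/a_i^2)$.
\end{lemma}

\begin{proof}
We may assume that $a_i\le2Y$. At the cost of a factor $2^n$, we may also assume that all the changes in the $y_{f_i}$ are positive. Condition on the part of $\omega$ orthogonal to the $f_i$, and let $t_i=\langle\omega,f_i\rangle$.

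Let $t$ and $\tilde t$ both belong to the event, and let $y,\tilde y\in[-Y,Y]^n$ be the values of $(y_{f_i})_i$ at the two minimizers. Starting from the minimizer at $t$, perform together all the modifications $i$ for which $\tilde t_i>t_i$. Their energies add. Use the result as a trial configuration at $\tilde t$. Then do the same with $t$ and $\tilde t$ exchanged. The sum of the two inequalities is
\[
\sum_ia_i|\tilde t_i-t_i|\le nE+(\tilde t-t)\cdot(\tilde y-y).
\]
If $|\tilde y_i-y_i|\le a_i/2$ for all $i$, it follows that $\sum_ia_i|\tilde t_i-t_i|\le2nE$.

Cover $[-Y,Y]^n$ by $\prod_i(6Y/a_i)$ boxes with sides $a_i/2$. The points $t$ of the event for which $y$ lies in a given box are contained in a weighted $\ell^1$ ball of volume
\[
\frac{(4nE)^n}{n!\prod_ia_i}\le\prod_i\frac{4eE}{a_i}.
\]
The density of $t$ is at most $1$, and the lemma follows.
\end{proof}

\subsection{The multiscale argument}
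Let
\[
\ell_0=N^5,\qquad \ell_{k+1}=\ell_k^2,\qquad T_k=\ell_k^{1/10},\qquad J_k=\lceil\ell_k^{1/2}\rceil .
\]
Let $\mathsf B(z,\ell)$ be the set of blocks within distance $\ell$ of $z$. All blocks considered below lie, together with their $10$-neighbourhoods, inside $\Lambda$. A block that is not good is \emph{bad}. For an integer $j$, called the \emph{level}, we define events $\cA_k(z,j)$ recursively.

The event $\cA_0(z,j)$ is that $\mathsf B(z,\ell_0)$ contains a bad block. The event $\cA_{k+1}(z,j)$ is that one of the following occurs.
\begin{itemize}
\item A \emph{resonance}: for some $f\in\cF_z$ there is $\sigma''$, equal to $\sigma$ outside $\mathsf B(z,\ell_{k+1})$, with
\[
H(\sigma'')-H(\sigma)\le\en\,e^{2j},\qquad|y_f(\sigma'')-y_f(\sigma)|\ge\en\,\mathsf w(f)e^{j+T_{k+1}} .
\]
\item The event $\cA_k(z_i,j)$ occurs for $J_k$ centres $z_i\in\mathsf B(z,\ell_{k+1}/2)$ at mutual distance at least $3\ell_k$.
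\end{itemize}

\begin{lemma}\label{lem:prob}
If $N$ is large, then $\P(\cA_k(z,j))\le e^{-T_k/2}$ for all $k,z,j$ and all $\eps>0$.
\end{lemma}

\begin{proof}
Unfolding the definition writes $\cA_k(z,j)$ as a union of intersections of elementary events. Each elementary event is a bad block, or a resonance of some scale $k'$ with a specified $f$. Those in one intersection belong to well separated boxes and have the same level.

Assign $p=e^{-cN}$ to a bad block, and $p=C\mathsf w(f)^{-2}e^{-2T_{k'}}$ to a resonance. The bad blocks of one intersection occur together with probability at most $\prod p$, by independence. The same is true of its resonances, by Lemma~\ref{lem:minami} with $Y=C\en$. So the intersection has probability at most $\prod p^{1/2}$, the product now running over all its elementary events.

Let $\Sigma_k$ be the sum of these products over all the intersections. Then
\[
\Sigma_0\le C\ell_0^de^{-cN/2},\qquad \Sigma_{k+1}\le CNe^{-T_{k+1}}+\big(C\ell_{k+1}^d\Sigma_k\big)^{J_k}.
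\]
Since $T_0=N^{1/2}$, induction gives $\Sigma_k\le e^{-T_k/2}$ for large $N$.
\end{proof}

Let $\sigma'$ be any other minimizer in $\Lambda$, with an arbitrary boundary condition. Call $z$ \emph{$k$-stalled} if it is good, $\dd(z)>0$, and $\dd(w)\le e^{T_k}\dd(z)$ for all good $w\in\mathsf B(z,\ell_k)$. By a \emph{path} we mean a sequence of blocks with steps of length at most $10$.

\begin{lemma}\label{lem:stall}
\begin{enumerate}[(i)]
\item If a path of bad blocks starts within distance $10$ of $z$ and leaves $\mathsf B(z,\ell_k/4)$, then $\cA_k(z,j)$ occurs for every $j$.
\item If $z$ is $k$-stalled, then $\cA_k(z,j)$ occurs for some $j$ with $|j-\log\dd(z)|\le4T_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k=0$, part (i) is immediate. For (ii), suppose that $\mathsf B(z,\ell_0)$ has no bad block. Repeated use of Proposition~\ref{prop:good}(a) then finds in it a block with $\dd\ge e^{\ell_0/3}\dd(z)$, so $z$ is not $0$-stalled.

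Assume both parts for $k$, and write $T=T_{k+1}$. On a path from the vicinity of $z$ that leaves $\mathsf B(z,\ell_{k+1}/4)$, we can mark blocks $z_i$, for $1\le i\le\ell_{k+1}/(100T\ell_k)$, whose distance from $z$ is within $10$ of $20iT\ell_k$. If the whole path is bad, then (i) at scale $k$ applies to every $z_i$. This proves (i) at scale $k+1$.

Now let $z$ be $(k+1)$-stalled. Let $\mathcal K$ be the set of blocks that can be reached from $z$ by a path on which each block is bad or has $\dd\ge e^{-3T}\dd(z)$.

\emph{Case 1: $\mathcal K\subset\mathsf B(z,\ell_{k+1}/4)$.} Let $U$ be the $4$-neighbourhood of $\mathcal K$. Blocks within distance $2$ of $\partial U$ are at distance between $3$ and $7$ from $\mathcal K$. They are therefore good and have $\dd<e^{-3T}\dd(z)$. Proposition~\ref{prop:good}(c) and (b) give $\sigma''$ and $f\in\cF_z$ with
\[
H(\sigma'')-H(\sigma)\le C\en\,\ell_{k+1}^de^{-6T}\dd(z)^2,\qquad|y_f(\sigma'')-y_f(\sigma)|\ge cN^{-1}\en\,\mathsf w(f)\dd(z).
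\]
This is a resonance at level $j=\lceil\log\dd(z)-2T\rceil$.

\emph{Case 2: a path in $\mathcal K$ leaves $\mathsf B(z,\ell_{k+1}/4)$.} Mark blocks $z_i$ on it as above. Follow the path from $z_i$ until it leaves $\mathsf B(z_i,\ell_k/4)$. If this piece is entirely bad, then $\cA_k(z_i,j)$ holds for all $j$.

Otherwise the piece contains a good block with $\dd\ge e^{-3T}\dd(z)$. Start there. As long as the current block is not $k$-stalled, move to a good block within distance $\ell_k$ at which $\dd$ is larger by a factor $e^{T_k}$. Because $z$ is $(k+1)$-stalled, this stops after at most $4T$ moves. It stops at a $k$-stalled block $z_i'$ with $|\log\dd(z_i')-\log\dd(z)|\le3T$. By induction, $\cA_k(z_i',j_i)$ occurs for some $j_i$ with $|j_i-\log\dd(z)|\le4T$.

The centres obtained for different $i$ are at least $3\ell_k$ apart, and there are at most $9T$ possible levels. So one level is shared by at least $\ell_{k+1}/(1000T^2\ell_k)=\ell_k^{3/5}/1000\ge J_k$ of them.
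\end{proof}

We now fix $N_0$ so that everything above holds for $N\ge N_0$. \emph{From here on, constants may depend on $N$.}

\begin{prop}\label{prop:stretched}
For all $\eps>0$ and $L\ge1$, we have $\E I(L)\le C\xi^C\exp\big(-c(L/\xi)^{1/20}\big)$.
\end{prop}

\begin{proof}
Take $\Lambda=\Lambda(4\ell_kb)$. By Lemma~\ref{lem:prob}, except with probability $C\ell_k^dT_ke^{-T_k/2}$, none of the events $\cA_k(z,j)$ with $|z|\le\ell_k$ and $|j|\le5T_k$ occurs. Assume this, and let $\sigma'$ be any minimizer in $\Lambda$.

Since $\dd\le2$ everywhere, Lemma~\ref{lem:stall}(ii) shows that $\dd(z)<2e^{-T_k}$ for all good $z\in\mathsf B(0,\ell_k)$. Let $\mathcal K$ consist of the block $0$ and the blocks reachable from it by a path through bad blocks. By Lemma~\ref{lem:stall}(i), $\mathcal K\subset\mathsf B(0,\ell_k/4)$. Apply Proposition~\ref{prop:good}(c) to the $4$-neighbourhood of $\mathcal K$. It gives $\sigma''$ with $\sigma''_0=\sigma'_0$ and
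\[
H(\sigma'')-H(\sigma)\le C\en\,\ell_k^de^{-2T_k}.
\]
Now use Lemma~\ref{lem:wegner} with $\gamma=\en\,e^{-T_k}$. Outside a further event of probability $C(\ell_kb)^Ce^{-T_k}$, every minimizer $\sigma'$ satisfies $|\sigma'_0-\sigma_0|^2\le C\ell_k^de^{-T_k}$.

Hence $\E I(4\ell_kb)\le C\xi^Ce^{-T_k/3}$. Given $L$, take the last $k$ with $4\ell_kb\le L$. Then $T_k\ge(L/4b)^{1/20}$, and the claim follows because $I$ is non-increasing. If there is no such $k$, the claim is trivial.
\end{proof}

\section{Exponential decay}\label{sec:exp}

Call a site $x$ \emph{$\ell$-regular} if any two minimizers in $\Lambda_x(\ell)$ satisfy
\[
|\sigma'_x-\sigma_x|\le\tfrac12\max_{\Lambda_x(\ell)}|\sigma'-\sigma| .
\]
This event depends only on the field in $\Lambda_x(\ell)$, and it increases with $\ell$. Unlike a bound on $I(L)$, it is informative however small the disagreement is, so it can be iterated.

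\subsection{From smallness to contraction}

\begin{lemma}\label{lem:regular}
For $\ell\ge C\ell_*$, a site fails to be $\ell$-regular with probability at most $\exp(-c(\ell/\xi)^{1/20})$.
\end{lemma}

\begin{proof}
It suffices to prove such a bound for $(2\ell+1)$-regularity of the origin, with $\ell$ an integer. Put $u=c(\ell/\xi)^{1/20}$, with $c$ small. For $\ell\ge C\ell_*$, all the powers of $\ell$, $\xi$ and $\eps^{\pm1}$ that occur below are at most $e^{u/1000}$.

Let $\sigma^0$ be the minimizer in $\Lambda(2\ell+1)$ for a fixed boundary condition. By Proposition~\ref{prop:stretched} and Lemma~\ref{lem:wegner}, the following hold except with probability $e^{-u/200}$:
\begin{itemize}
\item for each $x\in\Lambda(\ell+1)$, any two minimizers in $\Lambda_x(\ell)$ differ at $x$ by at most $e^{-u}$;
\item the conclusion of Lemma~\ref{lem:wegner} holds for $\sigma^0$ with $\gamma=e^{-u/100}$;
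\item $|h_x|\le e^{u/100}$ for all $x\in\Lambda(2\ell+1)$.
\end{itemize}

Use the coordinates $\sigma=(\sigma^0+\zeta)/|\sigma^0+\zeta|$, with $\zeta_x\perp\sigma^0_x$. Write $\zeta=(\alpha,\beta)$, where $\alpha$ is the restriction to $\Lambda(\ell)$ and $\beta$ the restriction to its outer boundary. Put $K=e^{u/40}$. For $\|\zeta\|\le1$, the second and third derivatives of $H$ are bounded by $K$. Also $\partial_\alpha H(0)=0$ and $\partial_\alpha^2H(0)\ge1/K$. Let
\[
\mathsf S=-\big(\partial_\alpha^2H(0)\big)^{-1}\partial_\alpha\partial_\beta H(0),\qquad\text{so that }\|\mathsf S\|\le K^2 .
\]

Let $\zeta,\zeta'$ be two solutions of $\partial_\alpha H=0$ with norms at most $t\le1/(2K^2)$. Subtracting the equations gives $\|\alpha-\alpha'-\mathsf S(\beta-\beta')\|\le K^2t\|\zeta-\zeta'\|$, and hence
\begin{equation}\label{eq:lin}
\|\alpha-\alpha'-\mathsf S(\beta-\beta')\|\le4K^4t\,\|\beta-\beta'\| .
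\end{equation}

Take any $\beta$ of norm $e^{-u/2}$, and a minimizer $\sigma$ in $\Lambda(\ell)$ with these boundary values. By~\eqref{eq:swap} and the second property above,
\[
\gamma\|\sigma-\sigma^0\|^2_{\Lambda(\ell)}\le C\|\sigma-\sigma^0\|_{\Lambda(\ell)}\|\beta\| .
\]
So its coordinates satisfy $\|\zeta\|\le Ke^{-u/2}$. By the first property, $|\alpha_0|\le2e^{-u}$. Applying~\eqref{eq:lin} with $\zeta'=0$ gives $|(\mathsf S\beta)_0|\le6K^5e^{-u}$. By linearity,
\[
|(\mathsf S\beta)_0|\le e^{-u/3}\|\beta\|\qquad\text{for all }\beta .
\]

Finally, by the first property, every minimizer in $\Lambda(2\ell+1)$ has $\|\zeta\|\le Ke^{-u}$. For two of them, \eqref{eq:lin} gives $|\alpha_0-\alpha'_0|\le(e^{-u/3}+4K^5e^{-u})\|\beta-\beta'\|$. This implies regularity.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $n_0=\lceil C_1\ell_*\rceil$ and $n_k=2^kn_0$. Consider the nested partitions of $\Z^d$ into \emph{$k$-cubes} of side $n_k$. Call a $k$-cube \emph{defective} if it contains a site that is not $n_k$-regular. By Lemma~\ref{lem:regular}, this has probability at most $\exp(-C_22^{k/20})$, where $C_2$ can be made as large as we wish by increasing $C_1$. For each $k$ these events are finitely dependent, with a range that does not depend on $k$.

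We may assume that $L/n_0$ is large. Let $k_*$ be the last $k$ with $n_k\le\sqrt{Ln_0}$. Fix a large constant $C_3$ and then a small $\alpha>0$, both depending only on $d$. Consider the following two events:
\begin{enumerate}[(1)]
\item No defective $k_*$-cube meets $\Lambda(L)$.
\item For every $k<k_*$, each connected set of at most $C_3L/n_k$ $k$-cubes that covers the origin contains at most $\alpha2^{-k/40}L/n_k$ defective cubes.
\end{enumerate}
Event (1) fails with probability at most $C\exp(-c(L/n_0)^{1/40})$. There are at most $e^{CL/n_k}$ ways to choose a set as in (2) together with a subset of it. So, for large $C_2$, event (2) fails at a given $k$ with probability at most $e^{-L/n_k}$. The total failure probability is therefore bounded as in~\eqref{eq:main}.

Assume (1) and (2). Let $\sigma,\sigma'$ be minimizers in $\Lambda(L)$, and suppose that $\delta=\sigma'-\sigma$ does not vanish at $x_0=0$. Given $x_i\in\Lambda(L/2)$, let $k_i\le k_*$ be the least $k$ for which $x_i$ is $n_k$-regular. Choose $x_{i+1}$ within distance $n_{k_i}$ of $x_i$ with $|\delta_{x_{i+1}}|\ge2|\delta_{x_i}|$. Since $|\delta|\le2$, the sequence leaves $\Lambda(L/2)$ after some number $n$ of steps, and
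\[
|\delta_0|\le2^{1-n}.
\]
It remains to show that $n\ge cL/n_0$.

List the $k_i$-cubes containing the points $x_i$, and erase loops so that the cubes are distinct. The distance between consecutive cubes is at most the side of the earlier one. The sides therefore add up to at least $L/8$. Keep an initial part of the list whose sides add up to a number between $L/10$ and $L/5$. A lattice path from the origin of length at most $CL$ meets all of its cubes.

For $k\ge1$, each $k$-cube in the list contains a defective $(k-1)$-cube. These defective cubes are distinct. They all belong to the connected set of $(k-1)$-cubes that meet the path or neighbour one that does. This set has at most $C_3L/n_{k-1}$ elements. By (2), the sides of all listed cubes with $k\ge1$ add up to at most
\[
\sum_{k\ge1}2\alpha2^{-(k-1)/40}L\le L/20 .
\]
So the list contains at least $L/(20n_0)$ cubes with $k=0$. Hence $n\ge L/(20n_0)$, which proves~\eqref{eq:main}.

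For the lower bound, let $\eps\le\eps_0$ and suppose that the block $0$ is good. Fix $e\in\Sp$. Let $s^\pm$ minimize $\cL$ among the configurations that equal $\pm e$ outside $\Lambda(r)$. Comparison with the constant configuration gives $\sum|Ds^\pm|^2\le C\tau r^{d-2}$. By the Poincar\'e inequality, the mean square of $s^\pm\mp e$ over $\Lambda(r)$ is at most $C\tau$. Lemma~\ref{lem:reg} and~\eqref{eq:holder} now give, for $1\le\rho\le r/2$,
\[
|s^\pm_0\mp e|\le C(\rho/r)^{1/4}+C(r/\rho)^{d/2}\tau^{1/2}.
\]
These constants depend only on $d$. So the right side is at most $\frac14$ for a suitable $\rho$, provided that $\tau$ was chosen small enough at the outset. The configurations $\Phi^1(s^\pm)$ are minimizers of $H$ in $\Lambda(r)$, and they differ by at least $1$ at the origin. Since $r\ge c\xi$ and the block is good with probability at least $\frac12$, the proof is complete. \qed

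\section{Open questions}

It is natural to expect that $\E I(L)$ decays exponentially, and that the logarithm in $\ell_*$ can be removed. Both seem to require a joint estimate for resonances of very different energies, which Lemma~\ref{lem:minami} does not provide.

At positive temperature one would have to control thermal fluctuations on all scales below $\xi$. In four dimensions the coupling $g_j$ of Section~\ref{sec:nf} no longer decreases at short scales, and the iteration does not apply as it stands.

Some lower bound on $N$ is probably needed in Theorem~\ref{thm:main}. For $N=2$ and $d=3$, a phase with power-law correlations, the Bragg glass, is predicted at weak disorder~\cite{GL95}. Establishing that phase, and deciding whether $N=3$ is already large enough, are open problems.

\end{document}
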